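# The optimal gradient complexity of nonconvex–strongly-concave minimax optimization with a Lipschitz Hessian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be $\ell$-smooth and $\mu$-strongly concave in $y$, let $\kappa=\ell/\mu$, and suppose that $\Phi=\max_y f(\cdot,y)$ has initial gap $\Delta$ and an $L_2$-Lipschitz Hessian. We prove that, for small $\epsilon$, the first-order complexity of finding an $\epsilon$-stationary point of $\Phi$ is $\Theta(\sqrt\kappa\,\Delta\ell^{1/2}L_2^{1/4}\epsilon^{-7/4})$, up to absolute constants. The upper bound is deterministic, and the lower bound holds for all randomized algorithms. This closes the polynomial gap left by Wang, Zhang and Zhang and removes the logarithmic factors from their upper bound. If instead $f$ has a $\rho$-Lipschitz Hessian, the complexity is $\Theta(\kappa^{7/8}\Delta\ell^{1/2}\rho^{1/4}\epsilon^{-7/4})$.

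## 1. Problem and results

Let $f:\mathbb R^{d_x}\times\mathbb R^{d_y}\to\mathbb R$ and $\Phi(x)=\max_yf(x,y)$. The class $\mathcal F$ consists of the functions satisfying the following conditions.

1. $\nabla f$ is $\ell$-Lipschitz, and each $f(x,\cdot)$ is $\mu$-strongly concave. We write $\kappa=\ell/\mu$.
2. $\nabla^2\Phi$ is $L_2$-Lipschitz, and $\nabla^2f$ is $\rho$-Lipschitz. Here $L_2,\rho\in(0,\infty]$. The value $\infty$ means that nothing is assumed about that Hessian, including its existence.
3. $\Phi(0)-\inf\Phi\le\Delta$ and $\Phi(0)-f(0,0)\le\Delta_y$.

A query returns $f(x,y)$ and $\nabla f(x,y)$. The algorithm knows the parameters and must output an *$\epsilon$-stationary point*, meaning a point $x$ with $\|\nabla\Phi(x)\|\le\epsilon$. The dimensions are unrestricted. The letters $c,C$ and the symbols $O,\Theta,\asymp$ involve only absolute constants.

### Previous results

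Without Hessian assumptions, the complexity is $\tilde\Theta(\sqrt\kappa\,\ell\Delta\epsilon^{-2})$ [2, 3, 4]. For $L_2<\infty$, Wang, Zhang and Zhang [1] proved the bounds
$$\tilde O\big(\sqrt\kappa\,\Delta\ell^{1/2}L_2^{1/4}\epsilon^{-7/4}\big)\qquad\text{and}\qquad\Omega\big(\sqrt\kappa\,\Delta\ell^{3/7}L_2^{2/7}\epsilon^{-12/7}\big),$$
the latter for zero-respecting algorithms. They asked which bound is loose. To my knowledge, these remain the best first-order bounds; see also the comparison in [11, Table 1]. When only $\rho$ is given, the estimate $L_2\le(1+\kappa)^3\rho$ used in [1] yields $\tilde O(\kappa^{5/4}\Delta\ell^{1/2}\rho^{1/4}\epsilon^{-7/4})$.

Two neighbouring problems have been settled.

* **Minimization.** Li and Lin [7] removed the logarithm from the $\tilde O(\epsilon^{-7/4})$ bound of [5]. Zhou [8] raised the deterministic lower bound of [6] from $\epsilon^{-12/7}$ to $\epsilon^{-7/4}$, and [9, 10] obtained this exponent for randomized algorithms. These bounds involve no dual condition number.
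* **Minimax problems with a full Hessian oracle.** The optimal high-accuracy rate is $\kappa^{3/4}\epsilon^{-3/2}$, up to logarithms [11, 12].

### New results

Define
$$M=\min\{L_2,\ \kappa^{3/2}\rho,\ \ell^2/\epsilon\},\qquad T_0=\frac{\Delta M^{1/2}}{\epsilon^{3/2}},\qquad N=\frac{\Delta\ell^{1/2}M^{1/4}}{\epsilon^{7/4}}.$$

**Theorem 1 (upper bound).** Suppose $T_0\ge1$. There is a deterministic algorithm that, for every $f\in\mathcal F$, finds an $\epsilon$-stationary point with at most
$$C\sqrt\kappa\,\Big(N+\log\big(\kappa(1+\Delta_y/\Delta)\big)\Big)$$
gradient evaluations.

**Theorem 2 (lower bound).** There are absolute constants $c,C_0>0$ with the following property. If $\kappa\ge C_0$, $T_0\ge C_0$ and $\Delta_y\ge\Delta$, then there is a distribution on $\mathcal F$ under which every randomized algorithm making at most $c\sqrt\kappa N$ queries outputs an $\epsilon$-stationary point with probability at most $1/10$.

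The additive logarithm in Theorem 1 does not depend on $\epsilon$. Thus, for $\kappa\ge C_0$, $\Delta_y\ge\Delta$ and all sufficiently small $\epsilon$, the deterministic and randomized complexities are both $\Theta(\sqrt\kappa N)$. The table shows the dependence on $\kappa$ and $\epsilon$.

| Assumption | Upper bound in [1] | Lower bound in [1] | This paper |
|---|---|---|---|
| $\nabla^2\Phi$ Lipschitz | $\tilde O(\kappa^{1/2}\epsilon^{-7/4})$ | $\Omega(\kappa^{1/2}\epsilon^{-12/7})$ | $\Theta(\kappa^{1/2}\epsilon^{-7/4})$ |
| $\nabla^2f$ Lipschitz | $\tilde O(\kappa^{5/4}\epsilon^{-7/4})$ | $\Omega(\kappa^{1/2}\epsilon^{-12/7})$ | $\Theta(\kappa^{7/8}\epsilon^{-7/4})$ |

I do not claim that the additive term is optimal, and I claim no novelty for the case $L_2=\rho=\infty$.

### Techniques and credit

The algorithm runs restarted acceleration, in the spirit of [7], on the Moreau envelope of $\Phi$. The $O(\kappa^{3/2}\rho)$ bound on the envelope's Hessian Lipschitz constant appears in [11]; see also [12]. The inner solver uses a reformulation of Kovalev and Gasnikov [13].

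These ingredients alone lose a logarithm. An accelerated step is about $\epsilon^{-1/4}$ times larger than the gradient error that the method tolerates. Even a warm-started inner solve therefore costs about $\sqrt\kappa\log(1/\epsilon)$. The main new tool, Proposition 5, runs acceleration with only $O(1)$ bits of precision per step on average. Variable-precision products have been studied for Krylov methods, for example in [14].

The hard instance combines primal blocks [8], dual chains [1, 3, 4], gates with positive forcing [6, 9], and the placement of the nonlinearity in dual variables [11, 12]. To handle randomized algorithms, we put an independent random rotation on every link of the chain. As in [9], hidden information is disclosed on a fixed schedule.

## 2. The envelope and the inner solver

In Sections 2–4 we divide $f$ by $\ell$ and assume $\ell=1$. This preserves $\kappa$, $T_0$ and $N$.

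Let $y^*(x)=\arg\max_yf(x,y)$. It is standard [1, 2] that $\nabla\Phi(x)=\nabla_xf(x,y^*(x))$ is $2\kappa$-Lipschitz and that $\Phi+\frac12\|\cdot\|^2$ is convex. Define
$$P(z)=\min_x\{\Phi(x)+\|x-z\|^2\},$$
and let $x(z)$ be the minimizer. Then $P(0)-\inf P\le\Delta$ and
$$\nabla P(z)=2(z-x(z))=\nabla\Phi(x(z)).\tag{1}$$

**Lemma 3.** The map $x(\cdot)$ and the gradient $\nabla P$ are $2$-Lipschitz. If $M'=\min\{L_2,\kappa^{3/2}\rho\}$ is finite, then $\nabla^2P$ is $8M'$-Lipschitz.

*Proof.* Weak convexity and (1) give $\|x(z)-x(z')\|^2\le2\langle z-z',x(z)-x(z')\rangle$. Hence $x(\cdot)$ is $2$-Lipschitz and $z\mapsto z-x(z)$ is $1$-Lipschitz.

If $L_2<\infty$, implicit differentiation gives
$$\nabla^2P(z)=2I-4\big(\nabla^2\Phi(x(z))+2I\big)^{-1}.$$
The inverse has norm at most $1$, so the resolvent identity gives the Lipschitz constant $8L_2$.

If $\rho<\infty$, put $p(z)=(x(z),y^*(x(z)))$, $Eu=(u,0)$ and $\mathcal J_z=\nabla^2f(p(z))+2EE^\top$. If $\mathcal J_z(a,b)=2Eu$, pairing with $(a,-b)$ gives
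$$\|a\|^2+\mu\|b\|^2\le2\|u\|\|a\|.$$
Thus $\mathcal J_z$ is invertible and $\|2\mathcal J_z^{-1}E\|\le2\sqrt\kappa$. Differentiating $\nabla f(p(z))+2E(x(z)-z)=0$ gives $p'(z)=2\mathcal J_z^{-1}E$. Therefore $\nabla^2P(z)=2I-4E^\top\mathcal J_z^{-1}E$, and
$$\nabla^2P(z_1)-\nabla^2P(z_2)=p'(z_1)^\top(\mathcal J_{z_1}-\mathcal J_{z_2})\,p'(z_2).$$
This matrix has norm at most $(2\sqrt\kappa)^3\rho\|z_1-z_2\|$. ∎

A *state* is a pair $\omega=(w,y)\in\mathbb R^{d_x}\times\mathbb R^{d_y}$. Define
$$F_z(x,\omega)=f(x,y)+\|x-z\|^2-\tfrac14\|x-w\|^2,\qquad\Gamma_z(\omega)=P(z)-\min_xF_z(x,\omega).$$
In $x$, the function $F_z$ is $\frac12$-strongly convex and $\frac52$-smooth. In $\omega$, it is $\frac\mu2$-strongly concave and $1$-smooth. Moreover, $\nabla_xF_z$ is $\frac65$-Lipschitz in $\omega$. Strong convexity gives
$$F_z(x,\omega)-\min_{x'}F_z(x',\omega)\le\|\nabla_xF_z(x,\omega)\|^2.\tag{2}$$
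Call $\omega$ *$\tau$-accurate at $z$* if $\Gamma_z(\omega)\le\tau^2$.

**Lemma 4.**

(a) $\Gamma_z(\omega)\ge\frac14\|w-x(z)\|^2$, and $\min_\omega\Gamma_z(\omega)=0$.

(b) $\Gamma_0(0)\le8\kappa(\Delta+\Delta_y)$.

(c) From a $\tau$-accurate state at $z$, one can compute a $\tau'$-accurate state at $z'$ with at most
$$C\sqrt\kappa\,\log\Big(2+\frac{\tau+\|z-z'\|}{\tau'}\Big)$$
gradient evaluations.

*Proof.* (a) For the inequality, substitute $x=x(z)$. At $\omega^*=(x(z),y^*(x(z)))$, equation (1) shows that $x(z)$ minimizes $F_z(\cdot,\omega^*)$. Hence $\Gamma_z(\omega^*)=0$.

(b) By (2), $\Gamma_0(0)\le\Delta_y+\|\nabla_xf(0,0)\|^2$. Now use $\|\nabla\Phi(0)\|^2\le4\kappa\Delta$ and
$$\|\nabla_xf(0,0)-\nabla\Phi(0)\|^2\le\|y^*(0)\|^2\le2\kappa\Delta_y.$$

(c) For fixed $\omega$, the minimizer $\bar x$ of $F_z(\cdot,\omega)$ is $4$-Lipschitz in $z$. So $\nabla_z\Gamma_z(\omega)=2(\bar x-x(z))$ is $12$-Lipschitz in $z$. Since $\Gamma\ge0$, we get $\|\nabla_z\Gamma\|^2\le24\Gamma$, and therefore
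$$\sqrt{\Gamma_{z'}(\omega)}\le\sqrt{\Gamma_z(\omega)}+\sqrt6\,\|z-z'\|.$$
It remains to minimize $\Gamma=\Gamma_{z'}$ at an accelerated linear rate. Write $F=F_{z'}$.

Given a state $p=(w,y)$, take twelve gradient steps with step size $2/3$ on $F(\cdot,p)$, starting at $w$. Call the result $\tilde x$, and put
$$G=-\nabla_\omega F(\tilde x,p),\qquad\tilde\Gamma=P(z')-F(\tilde x,p).$$
The number $\tilde\Gamma$ is used only in the analysis. Each step contracts the distance to the minimizer $\bar x$ by $2/3$. Since $(2/3)^{12}<1/101$, we have $\|\tilde x-\bar x\|\le\|\tilde x-w\|/100$. Also $\|G\|\ge\frac12\|\tilde x-w\|$. Hence $\|\nabla_xF(\tilde x,p)\|\le\|G\|/20$, and so $\|\nabla_xF(\tilde x,p-G/8)\|\le\|G\|/5$.

Strong concavity of $F(\tilde x,\cdot)$ gives, for every state $u$,
$$\Gamma(u)\ge\tilde\Gamma+\langle G,u-p\rangle+\tfrac\mu4\|u-p\|^2.\tag{3}$$
Its smoothness and (2) give
$$\Gamma(p-G/8)\le\tilde\Gamma+\big(-\tfrac18+\tfrac1{128}+\tfrac1{25}\big)\|G\|^2\le\tilde\Gamma-\tfrac1{16}\|G\|^2.\tag{4}$$

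These two inequalities suffice for Nesterov's argument. Let $\gamma=\sqrt\mu/4$, and let $u_0=\omega_0$ be the given state. With $G$ computed at $p$, iterate
$$p=\frac{\omega_t+\gamma u_t}{1+\gamma},\qquad q=(1-\gamma)u_t+\gamma p,\qquad\omega_{t+1}=p-\frac G8,\qquad u_{t+1}=q-\frac{2\gamma}\mu G.$$
Let $\omega^*$ minimize $\Gamma$. Average (3) at $\omega_t$ and $\omega^*$ with weights $1-\gamma$ and $\gamma$. Using $p-(1-\gamma)\omega_t=\gamma q$ and (4), we obtain
$$\Gamma(\omega_{t+1})\le(1-\gamma)\Gamma(\omega_t)+\gamma\langle G,q-\omega^*\rangle-\tfrac{\gamma\mu}4\|p-\omega^*\|^2-\tfrac1{16}\|G\|^2.$$
We also have
$$\tfrac\mu4\|u_{t+1}-\omega^*\|^2=\tfrac\mu4\|q-\omega^*\|^2-\gamma\langle G,q-\omega^*\rangle+\tfrac1{16}\|G\|^2.$$
Add these relations and use convexity of the squared norm. The quantity $\Gamma(\omega_t)+\frac\mu4\|u_t-\omega^*\|^2$ contracts by $1-\gamma$. As $\Gamma$ is $\frac\mu2$-strongly convex, $\Gamma(\omega_t)\le2(1-\gamma)^t\Gamma(\omega_0)$. This proves (c). ∎

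## 3. Acceleration with constant average precision

Let $H$ be symmetric with $\|H\|\le\frac12$. It may be indefinite. For an integer $b\ge1$, a *product of precision $b$* takes a vector $u$ and returns a vector within $2^{-b}\|u\|$ of $Hu$. The error may be adversarial. Write
$$Q(s)=\langle g,s\rangle+\tfrac12\langle s,Hs\rangle.$$

**Proposition 5.** Let $K\ge1$ be an integer, let $\delta>0$ and $D=K\delta$, and let $g$ be a given vector with $\|g\|<D$. The routine below returns one of the following:

* a *stationary step* $s$, with $\|s\|\le KD$ and $\|g+Hs\|\le2\delta$;
* a *descent step* $s$, with $\|s\|\le3KD$ and $Q(s)\le-D^2/16$.

The precisions of its products sum to $O(K)$, and each is at most $b_*=\lceil11+5\log_2K\rceil$. If $K=1$, it returns the stationary step $s=0$ and uses no products.

### 3.1 The routine

For $k\ge1$, let $h=h(k)$ be the largest power of two dividing $k$. For a sequence $u$, define
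$$(\mathcal Eu)_k=\tfrac18\big(15u_{k-h}-10u_{k-3h}+3u_{k-5h}\big).$$
This extrapolation is exact on polynomials of degree at most two.

Put $\sigma=\delta/144$, and set $s_k=a_k=0$ for $k\le0$. The vector $a_k$ will approximate $Hs_k$. Write $\partial u_k=u_k-u_{k-1}$ and $v_k=\partial s_k$. For $k=1,2,\dots$, do the following.

1. Set $p_k=2s_{k-1}-s_{k-2}$ and $s_k=p_k-g-(2a_{k-1}-a_{k-2})$. Let $\bar p_k=\frac1k\sum_{j=1}^kp_j$.
2. If $\|v_k\|\ge D$, return $s_k$ as a descent step. Otherwise, if $k=K$, return $\bar p_K$ as a stationary step.
3. Put $r_k=s_k-(\mathcal Es)_k$. Let $b_k$ be the least positive integer with $2^{-b_k}\|r_k\|\le\frac\sigma2h(k)^{-3}$. Compute a product $\widehat{Hr_k}$ of precision $b_k$, and set $a_k=(\mathcal Ea)_k+\widehat{Hr_k}$.

Let $n\le K$ be the index at which the routine returns. For $k<n$ we have $\|s_k\|\le KD$, hence $\|r_k\|\le\frac92KD$. Since $h(k)\le K$, this gives $b_k\le b_*$.

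### 3.2 Correctness

Each of $k-h,k-3h,k-5h$ is divisible by $2h$. The absolute values of the coefficients of $\mathcal E$ sum to $\frac72$, and $\frac72\cdot\frac18+\frac12<1$. By induction,
$$\|a_k-Hs_k\|\le\sigma h(k)^{-3}\le\sigma\qquad(1\le k<n).$$
Thus, for $1\le k\le n$,
$$\partial^2s_k=-(g+Hp_k)-\xi_k,\qquad\|\xi_k\|\le3\sigma.\tag{5}$$
Put $B=I-H$, so that $\frac12I\preceq B\preceq\frac32I$, and write $\|v\|_B^2=\langle v,Bv\rangle$. Since $p_k=s_k-\partial^2s_k$, equation (5) is equivalent to
$$(\mathcal Ls)_k=-g-\xi_k,\qquad\text{where }\mathcal L=B\partial^2+H.\tag{6}$$
Summing (5) gives
$$\|g+H\bar p_k\|\le\|v_k\|/k+3\sigma.\tag{7}$$
Together with $\|p_k\|\le kD$, this proves the claims about a stationary step.

Suppose that a descent step is returned. Since $v_1=-g$, we have $n\ge2$. Differencing (5) gives
$$v_n=B(2v_{n-1}-v_{n-2})+\xi_{n-1}-\xi_n.$$
Therefore $\|v_n\|\le5D$, and $\|s_n\|\le\sum_{k=1}^n\|v_k\|\le(n+4)D\le3KD$.

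For $2\le k\le n$, equation (6) gives
$$\begin{aligned}
Q(s_k)-Q(s_{k-1})&=\tfrac12\langle(g+Hs_k)+(g+Hs_{k-1}),v_k\rangle\\
&\le-\tfrac12\langle B(v_k-v_{k-2}),v_k\rangle+3\sigma\|v_k\|\\
&\le-\tfrac14\|v_k\|_B^2+\tfrac14\|v_{k-2}\|_B^2+3\sigma\|v_k\|.
\end{aligned}$$
Also $Q(s_1)\le-\frac34\|g\|^2\le-\frac14\|v_1\|_B^2$. Summing yields
$$Q(s_n)\le-\tfrac14\|v_n\|_B^2+9\sigma KD\le-\tfrac18D^2+\tfrac1{16}D^2=-\tfrac1{16}D^2.$$

### 3.3 Total precision

Assume $n\ge2$, since otherwise there are no products. We show that the third differences of the trajectory are small on average. This makes the residuals $r_k$ small.

**Step 1: a Fourier inequality.** Every finitely supported vector sequence $u$ on $\mathbb Z$ satisfies
$$\sum_j\|\partial^3u_j\|^2\le64\sum_j\|(\mathcal Lu)_j\|^2.\tag{8}$$
By diagonalizing $H$ and applying Parseval's identity, it suffices to show that
$$|(1-\lambda)\zeta^2+\lambda|\ge|\zeta|^3/8\qquad\text{for }\zeta=1-e^{-i\theta},\ \lambda\in[-\tfrac12,\tfrac12].$$
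We have $\zeta^2=-|\zeta|^2e^{-i\theta}$. If $|\zeta|^2\le2$, the imaginary part of $(1-\lambda)\zeta^2+\lambda$ has modulus
$$(1-\lambda)|\zeta|^3|\cos(\theta/2)|\ge|\zeta|^3/(2\sqrt2).$$
If $|\zeta|^2\ge2$, the full modulus is at least $\frac12|\zeta|^2-\frac12\ge\frac14|\zeta|^2\ge\frac18|\zeta|^3$.

**Step 2: localization.** For $j\in\mathbb Z$, put $\tilde s_j=s_{\min(j,n-1)}-\bar p_{n-1}$. Then $\|\partial\tilde s_j\|\le D$ and $\|\tilde s_j\|\le2nD$. By (6) and (7),
$$\|(\mathcal L\tilde s)_j\|\le\frac D{n-1}+6\sigma\le\frac{3D}n\qquad(1\le j<n).$$
Let $\phi_j=\sin^2(\pi j/n)$ for $0\le j\le n$, and $\phi_j=0$ otherwise. Then $|\partial\phi_j|\le C/n$ and $|\partial^2\phi_j|\le C/n^2$. The product rule gives
$$\partial^2(\phi\tilde s)_j=\phi_j\partial^2\tilde s_j+e_j,\qquad e_j=2\,\partial\phi_j\,\partial\tilde s_{j-1}+\partial^2\phi_j\,\tilde s_{j-2},$$
$$\partial^3(\phi\tilde s)_j=\phi_j\partial^3\tilde s_j+\partial\phi_j\,\partial^2\tilde s_{j-1}+\partial e_j.$$
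Consequently, both $\mathcal L(\phi\tilde s)$ and $\partial^3(\phi\tilde s)-\phi\,\partial^3\tilde s$ have $O(n)$ nonzero entries, each of norm $O(D/n)$. Applying (8) to $\phi\tilde s$ gives
$$\sum_{j=1}^{n-1}\phi_j^2\|\partial^3s_j\|^2\le CD^2/n.\tag{9}$$

Put $t_j=(\|\partial^3s_j\|/\delta)^{1/4}$. Young's inequality $XY\le X^{8/7}+Y^8$ gives, for $1\le j<n$,
$$t_j\le(K/n)^{1/4}\Big(\phi_j^{-2/7}+\frac{n^2}{D^2}\phi_j^2\|\partial^3s_j\|^2\Big).$$
Since $\phi_j\ge(2\min\{j,n-j\}/n)^2$, we have $\sum_{j=1}^{n-1}\phi_j^{-2/7}\le Cn$. With (9), this proves
$$\sum_{j=1}^{n-1}t_j\le Cn(K/n)^{1/4}\le CK.\tag{10}$$

**Step 3: summing the precisions.** Fix $1\le k<n$. Let $h=h(k)$ and $W_k=\{j\ge1:k-5h<j\le k\}$. We use the identity
$$s_i=\sum_{j\le i}\binom{i-j+2}2\partial^3s_j.$$
For $i\ge k-5h$, the terms with $j\le k-5h$ form a quadratic polynomial in $i$, which $\mathcal E$ reproduces. For $i\le k$, the remaining coefficients are $O(h^2)$. Hence
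$$\frac{\|r_k\|}\delta\le Ch^2\sum_{j\in W_k}t_j^4\le Ch^2\Big(\sum_{j\in W_k}t_j\Big)^4.$$
Using $\log(1+X)\le\log h+X/h$, we obtain
$$b_k\le C\Big(1+\log h+\frac1h\sum_{j\in W_k}t_j\Big).$$
For each power of two $h$, at most $n/h$ indices $k<n$ have $h(k)=h$. Each $j$ lies in at most three of the corresponding sets $W_k$. By (10),
$$\sum_{k=1}^{n-1}b_k\le C\sum_{h=1,2,4,\dots}\frac{n(1+\log h)+K}h\le CK.$$
This proves Proposition 5. ∎

## 4. Proof of Theorem 1

Let $\Psi=P/4$, which is $\frac12$-smooth. By Lemma 4(a), a $\tau$-accurate state $(w,y)$ at $z$ gives the estimate $(z-w)/2$ of $\nabla\Psi(z)$ with error at most $\tau$. Set
$$\delta=\frac\epsilon{24},\qquad K=\max\big\{1,\lfloor(1000M\delta)^{-1/4}\rfloor\big\},\qquad D=K\delta,\qquad\eta=\frac{2^{-b_*}\delta}4,\qquad\tau=\frac{2^{-b_*}\eta}4.$$
Since $M\epsilon\le1$, we have $K\asymp(M\epsilon)^{-1/4}$. Also $c\epsilon K^{-10}\le\tau\le\delta/200$.

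If $K\ge2$, then $MK^4\delta\le1/1000$. In that case $M\epsilon<1$, so $M=M'$, and Lemma 3 shows that $\nabla^2\Psi$ is $2M$-Lipschitz.

**The algorithm.** Start at $z=0$ with the zero state, and repeat the following epoch.

1. Use Lemma 4(c) to compute and store a $\tau$-accurate state at $z$, starting from the previously stored state. Let $g$ be the resulting estimate of $\nabla\Psi(z)$.
2. If $\|g\|\ge D$, replace $z$ by $z-Dg/\|g\|$ and end the epoch.
3. Otherwise, run Proposition 5 with $H=\nabla^2\Psi(z)$, or with $H=0$ if $K=1$. If it returns a descent step $s$, replace $z$ by $z+s$ and end the epoch.
4. If it returns a stationary step $s$, compute an $\epsilon/(8\kappa)$-accurate state $(w,y)$ at $z+s$. Output $w$.

**Implementing the products.** Products occur only when $K\ge2$. Let $u\ne0$ and $1\le b\le b_*$. Starting from the stored state, compute a $(2^{-b}\eta/4)$-accurate state at $z+\eta u/\|u\|$. Let $g'$ be its gradient estimate, and return $\|u\|(g'-g)/\eta$. The error is at most
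$$\big(M\eta+2^{-b}/4+\tau/\eta\big)\|u\|\le2^{-b}\|u\|.$$
By Lemma 4(c), this costs $O(\sqrt\kappa\,b)$ gradient evaluations.

**Descent.** Step 2 changes $\Psi$ by at most $-D^2+\tau D+D^2/4\le-D^2/2$. A descent step in Step 3 changes $\Psi$ by at most
$$Q(s)+\tau\|s\|+\tfrac M3\|s\|^3\le\Big(-\frac1{16}+\frac3{200}+\frac9{1000}\Big)D^2\le-\frac{D^2}{32}.$$
There are therefore at most $1+8\Delta/D^2$ epochs.

**The output.** If $K\ge2$, a stationary step satisfies
$$\|\nabla\Psi(z+s)\|\le2\delta+\tau+MK^4\delta^2\le3\delta.$$
If $K=1$, the same bound holds because $s=0$ and $\|g\|<\delta$. By (1), $\|\nabla\Phi(x(z+s))\|\le\epsilon/2$. The output is within $\epsilon/(4\kappa)$ of $x(z+s)$, so $\|\nabla\Phi(w)\|\le\epsilon$.

**The cost.** Successive centres $z$ are at distance at most $3K^2\delta$. After the first epoch, Step 1 therefore costs $O(\sqrt\kappa\log(2K))$. By Proposition 5, Step 3 costs $O(\sqrt\kappa K)$. These costs sum to
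$$O\Big(\sqrt\kappa\Big(K+\frac\Delta{K\epsilon^2}\Big)\Big)=O(\sqrt\kappa N),$$
where we used $N=T_0(M\epsilon)^{-1/4}$ and $T_0\ge1$.

The same relations give $\Delta/\epsilon^2\le N^2$. By Lemma 4(b, c), the first execution of Step 1 and the single execution of Step 4 together cost
$$O\big(\sqrt\kappa\log(2N\kappa(1+\Delta_y/\Delta))\big).$$
This proves Theorem 1. ∎

## 5. Proof of Theorem 2

Fix integers $m,n,T\ge1$. We first construct an instance on which finding a $1$-stationary point takes $Tmn$ queries. We then rescale it. The auxiliary notation in this section is independent of Sections 2–4.

### 5.1 The quadratic part

For $s,s'\in\mathbb R$ and $y=(y_0,\dots,y_n)$, define
$$W(s,s';y)=s^2+s'^2-\frac32\Big[\Big(\frac{y_0}{\sqrt n}-s\Big)^2+\sum_{k=1}^n(y_k-y_{k-1})^2+\Big(\frac{y_n}{\sqrt n}+s'\Big)^2\Big].$$
For fixed $y_0,y_n$, the middle sum has minimum $(y_n-y_0)^2/n$. The bracket therefore has minimum $(s+s')^2/3$, and
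$$\max_yW(s,s';y)=\tfrac12(s-s')^2.\tag{11}$$
The Hessian of $W$ has norm $O(1)$. Cauchy–Schwarz gives
$$\|y\|^2\le4n^2\Big[y_0^2/n+\sum_k(y_k-y_{k-1})^2\Big],$$
so $W$ is $3/(4n^2)$-strongly concave in $y$.

There are $T$ blocks. Block $i$ has a primal vector $x_i\in\mathbb R^{3m}$, dual vectors $y_{i,j}\in\mathbb R^{n+1}$ for $1\le j<3m$, and a dual vector $w_i\in\mathbb R^2$. We abbreviate $(\alpha_i,\beta_i)=w_i/n$. Smoothness and strong concavity are measured in the variables $w_i$.

Let $a,b\in\mathbb R^{3m}$ equal $m^{-1/2}$ on the first and last $m$ coordinates, respectively, and zero elsewhere. Define
$$\mathcal Q=\sum_{i=1}^T\Big[\frac12\|x_i\|^2+12m^2\sum_{j=1}^{3m-1}W(x_{i,j},x_{i,j+1};y_{i,j})-\frac\Lambda2(\alpha_i-a^\top x_i)^2-\frac\Lambda2(\beta_i-b^\top x_i)^2\Big],$$
where $\Lambda$ is chosen below.

By (11), maximizing over the $y_{i,j}$ turns the first two terms into $\frac12x_i^\top Ax_i$. Here $A=I+12m^2L$, and $L$ is the Laplacian of the path on $3m$ vertices. The smallest nonzero eigenvalue of $L$ is $4\sin^2(\pi/(6m))\ge4/(9m^2)$. Hence $\|A^{-1}-\mathbf1\mathbf1^\top/(3m)\|\le1/6$, and
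$$a^\top A^{-1}a,\quad a^\top A^{-1}b,\quad b^\top A^{-1}b\ \in\ [\tfrac16,\tfrac12].\tag{12}$$

### 5.2 The nonlinear part

Fix three $C^\infty$ functions:

* $\psi$ is nondecreasing, equals $0$ on $(-\infty,1]$, and equals $1$ on $[2,\infty)$;
* $\varphi$ is nonnegative and nondecreasing, $\varphi'$ has compact support, and $\varphi'=36$ on $[-1,19]$;
* $\chi=1-\psi$.

Define
$$G(\alpha,\beta)=-\varphi(\alpha_1)-\sum_{i=2}^T\psi(\beta_{i-1})\varphi(\alpha_i).$$
Its terms involve disjoint sets of variables. Thus $-CT\le G\le0$ and $\|\nabla G\|\le C\sqrt T$, and its second and third derivatives have operator norm $O(1)$.

Now take $d$ copies of all the variables, indexed by superscripts. Let $\theta\in\mathbb R^{2Td}$ collect all copies of all the pairs $(\alpha_i,\beta_i)$. For $R\ge T$, put
$$\hat G(\theta)=\chi(\|\theta\|/R)\,G(\theta^{(1)}).$$
For $j\le3$, the $j$th derivative of the cutoff has norm $O(R^{-j})$, in every dimension. By the product rule, there is an absolute constant $C_1\ge6$ such that, for all $R\ge T$,
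$$-C_1T\le\hat G\le0,\qquad\|\nabla\hat G\|\le C_1\sqrt T,\qquad\|\nabla^2\hat G\|,\ \|\nabla^3\hat G\|\le C_1.\tag{13}$$
Choose $\Lambda=2C_1m^2$ and $R=3C_1T$. Let $\bar f$ be the sum of $\hat G$ and the $d$ copies of $\mathcal Q$. Let $\bar\Phi$ be its maximum over all dual variables.

**Lemma 6.** There is an absolute constant $C_*\ge1$ such that:

* $\bar f$ is $C_*m^2$-smooth, and it is $m^2/n^2$-strongly concave in the dual variables;
* $\nabla^2\bar f$ is $C_*/n^3$-Lipschitz, and $\nabla^2\bar\Phi$ is $C_*$-Lipschitz;
* $\bar\Phi(0)-\inf\bar\Phi$ and $\bar\Phi(0)-\bar f(0,0)$ are at most $C_*T$.

*Proof.* Let $S$ map $x$ to all copies of $(a^\top x_i,b^\top x_i)$. Its rows are orthonormal, and the terms containing $\Lambda$ sum to $-\frac\Lambda2\|w/n-Sx\|^2$. Each variable appears in at most two $W$ terms. These facts and (13) give the smoothness bound.

The strong concavity modulus is at least $9m^2/n^2$ in the $y$ variables and at least $(\Lambda-C_1)/n^2\ge m^2/n^2$ in $w$. The two groups are uncoupled. The only nonquadratic term is $\hat G(w/n)$, which gives the bound for $\nabla^2\bar f$.

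Next,
$$\bar\Phi(x)=\frac12\sum_{i=1}^T\sum_{k=1}^d\langle x_i^{(k)},Ax_i^{(k)}\rangle+E(Sx),\qquad E(r)=\max_\theta\Big\{\hat G(\theta)-\frac\Lambda2\|\theta-r\|^2\Big\}.$$
The maximizer $\theta=\theta(r)$ satisfies
$$\theta=r+\nabla\hat G(\theta)/\Lambda,\qquad\nabla E(r)=\nabla\hat G(\theta).\tag{14}$$
Its derivative $\theta'=(I-\nabla^2\hat G(\theta)/\Lambda)^{-1}$ has norm at most $2$. By the resolvent identity, $\nabla^2E=\Lambda(\theta'-I)$ is $8C_1$-Lipschitz. Finally, $-C_1T\le\hat G\le E\le0$ gives both gap bounds. ∎

**Lemma 7.** If $\|\nabla\bar\Phi(x)\|\le1$, then $\|x\|\le R$ and $b^\top x_T^{(1)}\ge5$.

*Proof.* Let $\theta=\theta(Sx)$. Since $A\succeq I$, equations (13) and (14) give
$$\|x\|\le1+C_1\sqrt T,\qquad\|\theta\|\le\|x\|+\tfrac12\sqrt T<R.$$
The cutoff therefore equals $1$ near $\theta$.

Work in the first copy and omit superscripts. Put $p_i=-\partial G/\partial\alpha_i\ge0$ and $q_i=-\partial G/\partial\beta_i\ge0$. By (14), there are vectors $\zeta_i$ of norm at most $1$ such that
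$$Ax_i=p_ia+q_ib+\zeta_i,\qquad\alpha_i=a^\top x_i-p_i/\Lambda,\qquad\beta_i=b^\top x_i-q_i/\Lambda.$$
Write $F_i=p_i+q_i$. By (12) and $\Lambda\ge12$,
$$b^\top x_i\ge F_i/6-1,\qquad\alpha_i,\beta_i\in[F_i/12-1,\ F_i/2+1].$$

Suppose that $i=1$ or $\beta_{i-1}\ge2$. Then $p_i=\varphi'(\alpha_i)$. If $F_i<36$, then $\alpha_i\in[-1,19]$ and $p_i=36$, a contradiction. Hence $F_i\ge36$ and $\beta_i\ge2$. By induction, $F_T\ge36$, which gives $b^\top x_T\ge5$. ∎

### 5.3 Hiding the first copy

Call the scalar variables of $\mathcal Q$ *nodes*. After copying, each node $\nu$ carries a vector $V_\nu\in\mathbb R^d$.

In block $i$, order the $x$ and $y$ nodes along a path, placing the $n+1$ entries of $y_{i,j}$ between $x_{i,j}$ and $x_{i,j+1}$. The segment from $x_{i,m}$ to $x_{i,2m+1}$ has $h=(m+1)(n+2)$ edges. Assign *levels* as follows.

* The nodes of this segment get the consecutive levels $(i-1)h,\dots,ih$.
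* The earlier nodes of the path, and the node of $\alpha_i$, get level $(i-1)h$.
* The later nodes of the path, and the node of $\beta_i$, get level $ih$.

The highest level is $J=Th$. The form $\mathcal Q$ couples only nodes whose levels differ by at most one. The $i$th term of $G$ involves only level $(i-1)h$.

Let $U_1,\dots,U_J$ be independent Haar-distributed orthogonal $d\times d$ matrices. Put $O_0=I$, $O_j=U_jO_{j-1}$ and $u_j=O_je_1$. Define $\bar f_U$ by substituting $O_j^\top V_\nu$ for $V_\nu$ at every node of level $j$. This rotates the primal and dual spaces separately, so Lemma 6 still holds. The first copy of a node of level $j$ is now $\langle u_j,V_\nu\rangle$.

The value and gradient of the quadratic part of $\bar f_U$ are determined by the query $V$ and the following *link products*, for $1\le j\le J$:

* the forward products $U_jV_\nu$, for nodes $\nu$ of level $j-1$;
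* the backward products $U_j^\top V_\nu$, for nodes $\nu$ of level $j$.

Consider an auxiliary game. In round $t=1,\dots,J-1$, a player submits a query $V^t$ and receives all its link products, together with $u_t$. Let $\mathcal H_t$ be the history through round $t$, including the player's random seed. Let $k$ be $J$ times the number of nodes, and assume $d>k$. Write $\Pi_Z$ for the orthogonal projection onto a subspace $Z$.

**Lemma 8.** Let $0\le t<j\le J$. If $Z\subset\mathbb R^d$ is a subspace of dimension at most $k$ determined by $\mathcal H_t$, then
$$\mathbb E\|\Pi_Zu_j\|^2\le\frac{(2t+1)k}{d-k}.$$

*Proof.* We use induction on $t$. The case $t=0$ holds because $u_j$ is uniform on the sphere and independent of the seed.

For $t\ge1$, condition on the seed and on all $U_i$ with $i\ne j$. This fixes $u_0,\dots,u_{j-1}$, which include every direction disclosed through round $t$. The history then depends on $U_j$ only through an adaptive sequence of forward and backward products. Expose these one at a time, taking the forward products first in each round.

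Let $Y$ be the span of the forward inputs and backward outputs of $U_j$ exposed so far. Then $\dim Y\le k$, and the exposed information is exactly the restriction of $U_j$ to $Y$. By invariance of Haar measure, applied after each product, the restriction of $U_j$ to $Y^\perp$ is conditionally uniform among the isometries onto $(U_jY)^\perp$.

After the forward products of round $t$, the subspace $Y$ is determined by $\mathcal H_{t-1}$. At that moment, the induction hypothesis gives
$$\mathbb E\|\Pi_Yu_{j-1}\|^2\le\frac{(2t-1)k}{d-k}.$$
Each backward product either leaves $Y$ unchanged or adds a conditionally uniform unit direction in $Y^\perp$. It therefore increases this expectation by at most $1/(d-k)$. At the end of the round,
$$\mathbb E\|\Pi_Yu_{j-1}\|^2\le\frac{2tk}{d-k}.$$

Now write
$$u_j=U_j\Pi_Yu_{j-1}+U_j\Pi_{Y^\perp}u_{j-1}.$$
Given the conditioning and the exposed products, $Z$ and the first summand are fixed. The second summand is uniform on a centred sphere of radius at most $1$, in a subspace of dimension at least $d-k$. The cross term has mean zero, so
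$$\mathbb E\|\Pi_Zu_j\|^2\le\mathbb E\|\Pi_Yu_{j-1}\|^2+\frac k{d-k}.$$
This completes the induction. ∎

**Lemma 9.** Let $d\ge k+320R^2Jk^2$. Any randomized algorithm making at most $J-1$ queries to $\bar f_U$ outputs a $1$-stationary point with probability at most $1/10$.

*Proof.* We may assume that the algorithm makes exactly $J-1$ queries. Simulate it in the auxiliary game as follows. Answer query $t$ with the value and gradient of the function obtained from $\bar f_U$ by deleting the terms of $G$ of level at least $t$. This answer is determined by the query, its link products, and $u_0,\dots,u_{t-1}$.

Let $V^J$ be the output, padded with zero dual variables. Each $V^t$ is determined by $\mathcal H_{t-1}$. Consider the event
$$|\langle u_j,V_\nu^t\rangle|\le\frac{\|V_\nu^t\|}{4R}\quad\text{for all }1\le t\le J\text{ and all nodes }\nu\text{ of level }j\ge t.\tag{15}$$
There are at most $k$ pairs $(t,\nu)$. Apply Lemma 8 to each span of $V_\nu^t$. By Markov's inequality and a union bound, (15) fails with probability at most $32R^2Jk^2/(d-k)\le1/10$.

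On this event, every simulated answer is the true answer. Indeed, if the query has $\|\theta\|>2R$, both nonlinear parts vanish near it. Otherwise, every deleted term has $i\ge2$ and $|\beta_{i-1}^{(1)}|\le\frac12$, so it vanishes near the query. By induction on $t$, the true and simulated runs coincide.

The last $m$ primal nodes of block $T$ have level $J$. Thus (15) shows that the output, written in the unrotated coordinates, satisfies $b^\top x_T^{(1)}\le\|x\|/(4R)$. By Lemma 7, it is not $1$-stationary. ∎

### 5.4 Scaling

Choose
$$n=\Big\lfloor\sqrt{\kappa/C_*}\Big\rfloor,\qquad m=\Big\lceil\Big(\frac{8\sqrt{C_*}\,\ell^2}{M\epsilon}\Big)^{1/4}\Big\rceil,\qquad r=\frac{C_*m^2\epsilon}\ell,\qquad T=\Big\lfloor\frac\Delta{C_*\epsilon r}\Big\rfloor.$$
Since $M\epsilon\le\ell^2$, we have $m\asymp(\ell^2/(M\epsilon))^{1/4}$ and $r\asymp\sqrt{\epsilon/M}$. For sufficiently large $C_0$, the integers $n$ and $T$ are positive, with $n\asymp\sqrt\kappa$ and $T\asymp T_0$.

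Put $f(V)=\epsilon r\,\bar f_U(V/r)$. Lemma 6 gives the following bounds.

* The gradient of $f$ has Lipschitz constant at most $C_*m^2\epsilon/r=\ell$.
* The strong concavity modulus is at least $\ell/(C_*n^2)\ge\mu$.
* The Hessian of $\Phi$ has Lipschitz constant at most $C_*\epsilon/r^2\le M/(8C_*^{3/2})\le L_2$.
* The Hessian of $f$ has Lipschitz constant at most $M/(8C_*^{3/2}n^3)\le M/\kappa^{3/2}\le\rho$.
* Both initial gaps are at most $C_*T\epsilon r\le\Delta$.

Hence $f\in\mathcal F$ for every $U$. A point $x$ is $\epsilon$-stationary for $f$ exactly when $x/r$ is $1$-stationary for $\bar f_U$. Finally,
$$J-1\ge Tmn\ge c\,T_0\Big(\frac{\ell^2}{M\epsilon}\Big)^{1/4}\sqrt\kappa=c\sqrt\kappa\,N.$$
Lemma 9 now proves Theorem 2. ∎

## References

[1] N. Wang, J. Zhang, S. Zhang. Efficient first order method for saddle point problems with higher order smoothness. arXiv:2304.12453.

[2] T. Lin, C. Jin, M. I. Jordan. Near-optimal algorithms for minimax optimization. COLT, 2020.

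[3] H. Li, Y. Tian, J. Zhang, A. Jadbabaie. Complexity lower bounds for nonconvex-strongly-concave min-max optimization. NeurIPS, 2021.

[4] S. Zhang, J. Yang, C. Guzmán, N. Kiyavash, N. He. The complexity of nonconvex-strongly-concave minimax optimization. UAI, 2021.

[5] Y. Carmon, J. C. Duchi, O. Hinder, A. Sidford. "Convex until proven guilty": dimension-free acceleration of gradient descent on non-convex functions. ICML, 2017.

[6] Y. Carmon, J. C. Duchi, O. Hinder, A. Sidford. Lower bounds for finding stationary points I and II. Mathematical Programming, 2020 and 2021.

[7] H. Li, Z. Lin. Restarted nonconvex accelerated gradient descent: no more polylogarithmic factor in the $O(\epsilon^{-7/4})$ complexity. JMLR 24(157), 2023.

[8] D. Zhou. Sharp first-order lower bounds for higher-order smooth nonconvex optimization. arXiv:2606.05438.

[9] H. Zhang, W. Wu, C. Zhang, Y. Li, C. Zheng, C. Fang, H. Li, Z. Lin. Matching lower bounds for randomized first-order methods in Hessian-Lipschitz nonconvex optimization. arXiv:2610.00245.

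[10] H. Zhou, M. Sugiyama, T. Suzuki. Finding stationary points under higher-order smoothness: trapping algorithms and first-order lower bounds. arXiv:2610.02791.

[11] F. Zhang, H. Zhang, W. Wu, C. Zhang, C. Zheng, C. Fang, H. Li, Z. Lin. Matching full-Hessian oracle complexity for nonconvex–strongly-concave minimax optimization. arXiv:2610.16771.

[12] Q. Zhou, L. Chen, L. Luo, C. Liu. Envelope cubic regularized Newton method for nonconvex-strongly-concave minimax optimization. arXiv:2610.20345.

[13] D. Kovalev, A. Gasnikov. The first optimal algorithm for smooth and strongly-convex-strongly-concave minimax optimization. NeurIPS, 2022.

[14] S. Gratton, E. Simon, D. Titley-Peloquin, Ph. L. Toint. Minimizing convex quadratic with variable precision conjugate gradients. arXiv:1807.07476.
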